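\documentclass{amsart}
\usepackage{amssymb}
\newcommand{\IP}{\mathbb P}
\newcommand{\IE}{\mathbb E}
\newcommand{\IQ}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathcal F}
\newcommand{\h}{\mathsf h}
\newcommand{\m}{\mathsf m}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Chaos and extremes of polymers]{Multiplicative chaos and extremes of 2D Gaussian polymers in the weak disorder regime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $W_N(x)$ be the partition function of the two dimensional directed polymer started at $x$, in a Gaussian environment, at inverse temperature $\beta_N\sim\hat\beta\sqrt{\pi/\log N}$. For $\hat\beta<1$, the centered field $\sqrt{\log N}\log W_N(\cdot\sqrt N)$ is known to converge to a log-correlated Gaussian field. We prove, for every $\hat\beta\in(0,1)$, that its normalized exponentials converge to Gaussian multiplicative chaos in the whole subcritical phase of the chaos. We also prove that its recentered maximum converges in law to a Gumbel variable, randomly shifted by the logarithm of the mass of the critical chaos. The proofs rest on the fact that the polymer measure stays regular when the environment is tilted by powers of $W_N$ of order $\sqrt{\log N}$.
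\end{abstract}
\maketitle

\section{Introduction and statement of results}
This paper concerns the large values taken by the partition function of the planar directed polymer as its starting point varies. Let $\omega(i,x)$, $i\ge1$, $x\in\Z^2$, be independent standard Gaussian variables under $\IP$, and let $S$ be simple random walk started at $x$ under $\mathrm P_x$. Fix $\hat\beta\in(0,1)$ and put
\[
W_N(x)=\mathrm E_x\Big[e^{\sum_{i=1}^N\beta\omega(i,S_i)-N\beta^2/2}\Big],\qquad \beta=\beta_N=\frac{\hat\beta}{\sqrt{R_N}},
\]
where $R_N=\sum_{i=1}^N\mathrm P_0(S_{2i}=0)=\pi^{-1}\log N+O(1)$. A general reference on the model is \cite{Comets}. In this window, Caravenna, Sun and Zygouras \cite{CSZ17} proved that $W_N(0)$ is asymptotically log-normal. Lygkonis and Zygouras \cite[Theorem 1.1]{LZ} proved that for every fixed $q\in\R$,
\begin{equation}\label{eq:LZ}
\IE[W_N(0)^q]\longrightarrow(1-\hat\beta^2)^{-q(q-1)/2}.
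\end{equation}

Walks started at sites of different parity see independent environments. We therefore work on the even sublattice $\mathbb L\subset\Z^2$, and write $[y]$ for the point of $\mathbb L$ closest to $y\in\R^2$. Set
\[
H_N(z)=\frac1{\sigma\beta}\log W_N([z\sqrt N]),\qquad \sigma^2=\frac2{\pi(1-\hat\beta^2)}.
\]
Let $(X_t(z))_{t\ge0,z\in\R^2}$ be the centered continuous Gaussian field with
\[
\IE[X_s(z)X_t(z')]=K_{s\wedge t}(z,z'),\qquad K_t(z,z')=\int_0^t\exp\big(-e^{2u}|z-z'|^2/2\big)\,du.
\]
The random distribution $X=\lim_tX_t$ is the log-correlated Edwards--Wilkinson field, which by \cite{CSZ20} describes the fluctuations of spatial averages of $H_N$. Its Gaussian multiplicative chaos (GMC) and its critical chaos are the almost sure vague limits
\begin{gather*}
\mu^\gamma=\lim_{t\to\infty}\mu^\gamma_t,\qquad \mu_t^\gamma(dz)=e^{\gamma X_t(z)-\gamma^2t/2}dz,\\
\mu'=\lim_{t\to\infty}(2t-X_t(z))e^{2X_t(z)-2t}dz,
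\end{gather*}
see \cite{Kahane,DRSV}. The measure $\mu^\gamma$ vanishes exactly when $|\gamma|\ge2$.

Cosco and Zeitouni \cite{CZ1} asked whether
\[
\mu_N^\gamma(dz)=\frac{e^{\gamma H_N(z)}}{\IE e^{\gamma H_N(z)}}\,dz
\]
converges to a GMC, and how the extremes of $H_N$ behave. Both questions involve moments of $W_N$ of order $\sqrt{\log N}$. These were evaluated up to a factor $N^{o(1)}$ in \cite{CZ1,CZ2,CN}. Building on this, Cosco, Nakajima and Zeitouni \cite{CNZ} found the leading order of the maximum, and later did the same in the critical window \cite{CNZ2}. As far as we know, neither the convergence of $\mu_N^\gamma$ to a nontrivial chaos nor the tightness of the recentered maximum has been established for any $\hat\beta$. We answer both questions.

\begin{theorem}\label{th:gmc}
Let $\hat\beta\in(0,1)$. If $|\gamma|<2$, then $(H_N-\IE H_N,\mu_N^\gamma)$ converges in law to $(X,\mu^\gamma)$. If $|\gamma|\ge2$, then $\mu_N^\gamma\to0$ in probability.
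\end{theorem}
Here measures carry the vague topology, and fields are tested against finitely many continuous functions of compact support.

\begin{theorem}\label{th:max}
Let $\hat\beta\in(0,1)$. There are $c>0$ and a deterministic sequence
\begin{equation}\label{eq:mN}
m_N=\log N\int_0^1\sqrt{\frac{1-\hat\beta^2}{1-\hat\beta^2u}}\,du+O\big((\log N)^{1-c}\big)
\end{equation}
such that, for all disjoint compact nondegenerate rectangles $D_1,\dots,D_p$ and all $y_1,\dots,y_p\in\R$,
\[
\lim_{N\to\infty}\IP\Big(\sup_{D_i}H_N\le m_N+y_i\text{ for all }i\Big)=\IE\exp\Big(-\sum_{i=1}^pe^{-2y_i}\mu'(D_i)\Big).
\]
\end{theorem}

\begin{remark}
The leading term in \eqref{eq:mN} is the theorem of \cite{CNZ}. Up to an additive constant, $m_N$ is a median of the maximum over $[-1,1]^2$. The proof shows that, jointly with the field, the peaks of $H_N-m_N$ converge to a Poisson process of random intensity $\mu'(dz)\,2e^{-2y}dy$. If both parity classes are kept, the limits in the two theorems become, respectively, the average and the maximum of two independent copies.
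\end{remark}

\begin{remark}
As observed in \cite{CNZ}, the variance of $H_N$ per scale decreases from the macroscopic to the microscopic scales. So even a Gaussian field with this covariance falls outside the theory of \cite{DRZ}. The closest analogue of Theorem \ref{th:max} is the result of Maillard and Zeitouni \cite{MZ} on branching Brownian motion with decreasing variance.
\end{remark}

The only result on polymers that we import is the boundedness of the moments in \eqref{eq:LZ}. In Section \ref{sec:gmc} we split $H_N$ into scales, state our main technical estimate, Theorem \ref{th:tech}, and deduce Theorem \ref{th:gmc} from it. Section \ref{sec:max} deduces Theorem \ref{th:max}. There we avoid computing $m_N$: an iteration over shorter and shorter blocks of scales shows that the maximum has an almost critical exponential tail beyond its median, and this suffices to identify all subsequential limits. Theorem \ref{th:tech} is proved in Section \ref{sec:tech}. Section \ref{sec:disc} discusses what remains open. The appendices contain a point-to-point moment bound and some estimates on $X$.

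\section{Decomposition in scales, exponential moments, and proof of Theorem \ref{th:gmc}}\label{sec:gmc}
Constants $c,C$ may depend on $\hat\beta$ and on other fixed parameters, and $N$ is always large in terms of these. We write $\|\cdot\|_p$ for the norm of $L^p(\IP)$, and $|\cdot|_2$, $\langle\cdot,\cdot\rangle$ for the norm and inner product of $\ell^2(\Z^2)$.

We embed the model in continuous time. Write $\omega(i,x)=B_x(i)-B_x(i-1)$ with independent Brownian motions $B_x$, and put $S_t=S_{\lceil t\rceil}$. For $0\le s\le t\le N$ let
\[
Z_{s,t}(x,y)=\mathrm E\Big[e^{\beta\int_s^tdB_{S_u}(u)-\beta^2(t-s)/2}\1_{S_t=y}\Bigm|S_s=x\Big],\qquad Z_{s,t}(x)=\sum_yZ_{s,t}(x,y).
\]
Let $n=\lfloor\frac12\log N\rfloor$, so that $\beta^2\asymp1/n$. Put $r_u=e^{u-n}\sqrt N$, $t_0=0$, and $t_k=r_k^2$ for $1\le k\le n$. Let $\F_k$ be generated by the environment up to time $t_k$. For $x\in\mathbb L$ define
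\[
h_k(x)=\beta^{-1}\log Z_{0,t_k}(x),\qquad \Delta_k(x)=h_{k+1}(x)-h_k(x),\qquad\Delta_n=0.
\]
Decompositions of this kind, with a bounded number of time windows, are used in \cite{CD,CNZ}. The field $\Delta_k$ will be close to a Gaussian field of covariance
\[
c_k(x,x')=\sigma_k^2\int_k^{k+1}\exp\Big(-\frac{|x-x'|^2}{2r_u^2}\Big)du,\qquad\sigma_k^2=\frac2{\pi(1-\hat\beta^2k/n)}\le\sigma^2.
\]
The contribution of the top $\ell$ scales to $H_N$ is $X^N_\ell(z)=\sigma^{-1}(h_n-h_{n-\ell})([z\sqrt N])$. A \emph{$k$-box} is a set $\Lambda_k(a)=\{x\in\mathbb L:|x-a|_\infty\le r_k\}$ with $a\in\mathbb L$.

\subsection{The main estimate}
Lipschitz constants below refer to the supremum norm.

\begin{theorem}\label{th:tech}
Fix $\Gamma\ge1$ and $m\in\mathbb N$. There are $\F_k$-measurable variables $V_k(A)\ge1$, indexed by finite sets $A\subset\mathbb L$, which are translation covariant, increasing and subadditive in $A$, and satisfy $V_0(A)\le C|A|$, such that the following holds.

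\emph{(i)} Let $A_1,\dots,A_m$ be subsets of $k_0$-boxes, $x_i\in A_i$, and $V=V_{k_0}(\bigcup_iA_i)$. Let $\gamma_{i,k}$ be real numbers with $\sum_i|\gamma_{i,k}|\le\Gamma$ for each $k$. Set
\begin{gather*}
\Phi_K=\IE\Big[\exp\Big(\sum_{k=k_0}^{K-1}\sum_i\gamma_{i,k}\max_{A_i}\Delta_k\Big)\Bigm|\F_{k_0}\Big],\\
\eps_k=\log\frac{\Phi_{k+1}}{\Phi_k}-\frac12\sum_{i,i'}\gamma_{i,k}\gamma_{i',k}c_k(x_i,x_{i'}),\qquad k_0\le k<n.
\end{gather*}
Then $|\eps_k|\le C(n^{-c_0}+e^{-c_0(k-k_0)})$ for $k\ge k_0+\log V$, with a constant $c_0\in(0,\frac12]$. The remaining $|\eps_k|$ sum to at most $C(1+\log V)$.

\emph{(ii)} Let $A$ be a subset of a $k$-box, and let $\log F$ be a $\Gamma$-Lipschitz function of $h_k|_A$. Then $\IE[F\,V_k(A)^p]\le C_p\,\IE F$ for every $p$.

\emph{(iii)} Let $A,A'$ be at distance at least $Rr_k$, with $R\ge200$. If $(A,F)$ and $(A',F')$ are as in \emph{(ii)}, then
\[
\big|\log\IE[FF']-\log\IE F-\log\IE F'\big|\le Ce^{-cR}.
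\]
If instead $A,A'$ are each covered by $b$ $k$-boxes, and $F,F'$ are $1$-Lipschitz functions of $h_k|_A$ and $h_k|_{A'}$, then $|\mathrm{Cov}(F,F')|\le Cb^2e^{-cR}$.

\emph{(iv)} For each $\ell$, $(X_1^N,\dots,X^N_\ell)$ converges in law, locally uniformly in space, to $(X_1,\dots,X_\ell)$, and is asymptotically independent of $\F_{n-\ell}$. For $\varphi\in C_c(\R^2)$, the variance of $\int\varphi\,(H_N-X^N_\ell)$ is at most $C_\varphi e^{-2\ell}$.
\end{theorem}

Theorem \ref{th:tech} is assumed until Section \ref{sec:tech}. The idea of deriving convergence to GMC from multi-point exponential moments comes from \cite{LOS,CFLW}, which build on \cite{Ber}. In place of the barrier events used there, we use the following case of H\"older's inequality. For $w,T\ge0$, $U>0$ and $\theta\in(0,1)$,
\begin{equation}\label{eq:holder}
\IE[wT^\theta]\le\IE[wU^\theta]^{1-\theta}\,\IE[wTU^{\theta-1}]^\theta.
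\end{equation}

\subsection{A moment of order larger than one}
\begin{lemma}\label{lem:ui}
Let $\theta\in(0,1)$ and $(1+\theta)\gamma^2<4$. If $D$ is a square of side $e^{-\ell}$, $\ell\ge0$, then $\limsup_N\IE[\mu_N^\gamma(D)^{1+\theta}]\le Ce^{-(2+c)\ell}$.
\end{lemma}
\begin{proof}
Put $w_x=e^{\gamma h_n(x)/\sigma}/\IE e^{\gamma h_n(x)/\sigma}$ and $A=\{[z\sqrt N]:z\in D\}$. Then $\mu_N^\gamma(D)\le\frac2N\sum_{x\in A}w_x$. Fix $x\in A$. Say that $x'\in A$ has class $j$ if $j\ge1$ is the largest integer with $|x-x'|\ge200r_j$, and class $0$ if there is no such integer. Class $j$ has at most $CNe^{-2(n-j)}$ elements, and is empty for $j>n-\ell$. Let $T_j$ be the sum of $\frac2Nw_{x'}$ over class $j$, and set
\[
U=e^{\gamma(h_n-h_j)(x)/\sigma},\qquad\Sigma=\frac{\gamma^2}{\sigma^2}\sum_{k=j}^{n-1}\sigma_k^2\le\gamma^2(n-j).
\]
We use Theorem \ref{th:tech}(iii) at level $j$ (recall that $h_0=0$), and (i) with $k_0=0$ at the levels $k\ge j$. Since $c_k\le\sigma_k^2$, this gives for $x'$ of class $j$
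\[
\IE[w_xU^\theta]\le e^{((1+\theta)^2-1)\Sigma/2+\mathcal R},\qquad
\IE[w_xw_{x'}U^{\theta-1}]\le e^{((1+\theta)^2-2)\Sigma/2+\mathcal R},
\]
where $\mathcal R=C+C(n-j)n^{-c_0}$. By \eqref{eq:holder},
\[
\IE[w_xT_j^\theta]\le C\exp\big(\theta(1+\theta)\Sigma/2-2\theta(n-j)+\mathcal R\big)\le Ce^{-c(n-j)}.
\]
Now use $(\sum_jT_j)^\theta\le\sum_jT_j^\theta$, and sum over $j\le n-\ell$ and $x\in A$.
\end{proof}

\subsection{Proof of Theorem \ref{th:gmc}}
Let $w_N$ be the density of $\mu_N^\gamma$. Since $\IE w_N=1$, the measures $\mu_N^\gamma$ are tight. Let $(\mu,(X_\ell)_{\ell\in\mathbb N})$ be a subsequential limit in law of $(\mu_N^\gamma,(X_\ell^N)_{\ell\in\mathbb N})$, and let $\mathcal X_\ell=\sigma(X_1,\dots,X_\ell)$. We show that $\mu=\mu^\gamma$ almost surely.

Let $G\ge0$ be a bounded continuous function of finitely many values of $X_1,\dots,X_\ell$, and let $G_N$ be the same function of $X^N_1,\dots,X_\ell^N$. By Theorem \ref{th:tech}(i), the joint Laplace transform of these values converges under $\IP$ tilted by $w_N(z)$, and also under $\IP$ tilted by $w_N(z)w_N(z')$. Indeed, it is a ratio of two quantities $\Phi_n$ whose coefficients differ only on the top $\ell$ levels. The limit is the Laplace transform for the correspondingly tilted Gaussian field.

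Next, use (iii) at level $n-\ell'$ and (i) above that level, and let $N\to\infty$ and then $\ell'\to\infty$. This shows that $\IE[w_N(z)w_N(z')]\to e^{\gamma^2K_\infty(z,z')}$, locally uniformly off the diagonal. Hence, for $z\ne z'$,
\begin{align*}
\IE[G_Nw_N(z)]&\to\IE\big[Ge^{\gamma X_\ell(z)-\gamma^2\ell/2}\big],\\
\IE[G_Nw_N(z)w_N(z')]&\to e^{\gamma^2(K_\infty-K_\ell)(z,z')}\,\IE\big[Ge^{\gamma X_\ell(z)+\gamma X_\ell(z')-\gamma^2\ell}\big].
\end{align*}
Let $\varphi\in C_c(\R^2)$ and $\psi\in C_c(\R^4)$ be nonnegative, with $\psi$ supported off the diagonal. Since $G$ is arbitrary, Fatou's lemma gives
\begin{equation}\label{eq:cond}
\IE[\mu(\varphi)|\mathcal X_\ell]\le\mu_\ell^\gamma(\varphi),\qquad
\IE[\mu^{\otimes2}(\psi)|\mathcal X_\ell]\le(\mu_\ell^\gamma)^{\otimes2}\big(\psi e^{\gamma^2(K_\infty-K_\ell)}\big).
\end{equation}
If $|\gamma|\ge2$, letting $\ell\to\infty$ in the first bound gives $\mu=0$.

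Let $|\gamma|<2$. Lemma \ref{lem:ui} gives uniform integrability, so the first bound in \eqref{eq:cond} is an equality. Summing the lemma over a cover by open squares of side $e^{-\ell}$, and letting $\ell\to\infty$, shows that $\mu$ has no atoms. So $\mu^{\otimes2}$ does not charge the diagonal. Letting $\ell\to\infty$ in \eqref{eq:cond}, we find
\[
\IE[\mu(\varphi)|\mathcal X_\infty]=\mu^\gamma(\varphi),\qquad\IE[\mu(\varphi)^2|\mathcal X_\infty]\le\mu^\gamma(\varphi)^2.
\]
The conditional variance vanishes, so $\mu=\mu^\gamma$. Joint convergence with $H_N-\IE H_N$ follows from Theorem \ref{th:tech}(iv), since $\IE X_\ell^N\to0$ by (i). \qed

\section{The maximum - Proof of Theorem \ref{th:max}}\label{sec:max}
We use Theorem \ref{th:tech} with $\Gamma=100$ and $m=2$. For a $k$-box $\Lambda$ put $M_k(\Lambda)=\max_\Lambda h_k$, and write $M_k=M_k(\Lambda_k(0))$. The critical exponent at level $k$ is $\gamma_k=2/\sigma_k<3$. It decreases with $k$.

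\subsection{One block of scales}
Let $K=k+\ell\le n$, where $\ell_0\le\ell\le n/\ell_0$ and $\ell_0$ is a large constant. With $c_1=c_0/2$, put
\[
\Sigma_j=\sum_{i=j}^{K-1}\sigma_i^2,\qquad\Sigma=\Sigma_k,\qquad s=s(\ell)=\ell^{1-c_1}+\ell^{3/2}n^{-1/2},\qquad\theta=\frac s\ell\le\frac12.
\]
Note that $\log\ell+\ell n^{-c_0}+\ell^2/n\le C\theta s$. Define
\[
J(y)=\sup_{0\le\gamma\le4}\big(\gamma y-\gamma^2\Sigma/2\big),\qquad F(y)=e^{2\ell}\,\IE e^{-J(y-M_k)},
\]
and choose $y_0$ with $F(y_0)=1$.

\begin{proposition}\label{prop:block}
We have
\begin{gather}
\IP(M_K\ge y)\le e^{Cs}F(y)\quad\text{for all }y,\label{eq:up}\\
\IP(M_K\ge y_0-Cs)\ge e^{-Cs}.\label{eq:low}
\end{gather}
\end{proposition}
\begin{proof}
Cover $\Lambda_K(0)$ by $Ce^{2\ell}$ $k$-boxes $\Lambda$. On $\Lambda$ we have $h_K\le M_k(\Lambda)+\sum_{i=k}^{K-1}\max_\Lambda\Delta_i$. Chernoff's bound and Theorem \ref{th:tech}(i) give
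\[
\IP\big(\max_\Lambda h_K\ge y\bigm|\F_k\big)\le V_k(\Lambda)^Ce^{Cs}e^{-J(y-M_k(\Lambda))}.
\]
Since $J$ is $4$-Lipschitz, Theorem \ref{th:tech}(ii) yields \eqref{eq:up}.

We turn to \eqref{eq:low}. By (ii), for a large constant $C_1$, the event $V_k(\Lambda)\le C_1$ carries at least half of $\IE e^{-J(y_0-M_k(\Lambda))}=e^{-2\ell}$. The event $J(y_0-M_k(\Lambda))\ge2\ell+2$ carries less than a quarter. So there is an integer $b\in[0,C\ell]$ with $J(b)\le2\ell+6$ such that
\[
E_\Lambda=\{M_k(\Lambda)\ge y_0-b,\ V_k(\Lambda)\le C_1\}\quad\text{satisfies}\quad\IP(E_\Lambda)\ge c\ell^{-1}e^{J(b)-2\ell}.
\]
As $J(4\Sigma)=8\Sigma>5\ell$, we have $\gamma:=b/\Sigma\le4$ and $J(b)=\gamma^2\Sigma/2$.

Take $ce^{2\ell}$ $k$-boxes in $\Lambda_K(0)$ at mutual distance at least $200r_k$. By Markov's inequality and Theorem \ref{th:tech}(iii), for two distinct boxes of this family,
\[
\IP(E_\Lambda)\le e^{\gamma^2\Sigma/2-2\ell},\qquad\IP(E_\Lambda\cap E_{\Lambda'})\le Ce^{\gamma^2\Sigma-4\ell}.
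\]
Let $x_\Lambda$ maximize $h_k$ on $\Lambda$, and put
\[
w_\Lambda=\1_{E_\Lambda}e^{\gamma(h_K-h_k)(x_\Lambda)-\gamma^2\Sigma},\qquad T=\sum_\Lambda w_\Lambda.
\]
Theorem \ref{th:tech}(i), applied given $\F_k$, shows that
\[
\IE w_\Lambda\ge e^{-2\ell-C\theta s},\qquad\IE w_\Lambda^{1+\theta}\le e^{-2\ell+\theta^2\gamma^2\Sigma/2+C\theta s}\le e^{-2\ell+C\theta s}.
\]
Fix $\Lambda$, and sort the other boxes $\Lambda'$ by the largest $j\in[k,K]$ with $r_j\le\mathrm{dist}(\Lambda,\Lambda')$. Class $j$ has at most $Ce^{2(j-k)}$ elements, and on it $\sum_{i<j}c_i(x_\Lambda,x_{\Lambda'})\le C$. With $U=e^{\gamma(h_K-h_j)(x_\Lambda)}$, (i) gives
\begin{align*}
\IE[w_\Lambda U^\theta]&\le\exp\big(-2\ell+((1+\theta)^2-1)\gamma^2\Sigma_j/2+C\theta s\big),\\
\IE[w_\Lambda w_{\Lambda'}U^{\theta-1}]&\le\exp\big(-4\ell+((1+\theta)^2-2)\gamma^2\Sigma_j/2+C\theta s\big).
\end{align*}
Moreover $\gamma^2\Sigma_j/2\le(2\ell+6)\Sigma_j/\Sigma\le2(K-j)+C\theta s$. If $T_j$ is the sum of $w_{\Lambda'}$ over class $j$, then \eqref{eq:holder} gives
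\[
\IE[w_\Lambda T_j^\theta]\le\exp\big(-2\ell+\theta(1+\theta)\gamma^2\Sigma_j/2-2\theta(K-j)+C\theta s\big)\le e^{-2\ell+C\theta s}.
\]
Summing over $j$ and $\Lambda$, we obtain $\IE T^{1+\theta}\le e^{C\theta s}$.

Let $T'$ be the part of $T$ coming from boxes with $(h_K-h_k)(x_\Lambda)\ge b-C_2s$. Using (i) with coefficient $\gamma-\theta$, we get $\IE[T-T']\le e^{C\theta s-C_2\theta s}$. For $C_2$ large it follows that $\IE T'\ge e^{-C\theta s}$. H\"older's inequality then gives
\[
\IP(T'>0)\ge\big((\IE T')^{1+\theta}/\IE T^{1+\theta}\big)^{1/\theta}\ge e^{-Cs}.
\]
On $\{T'>0\}$ we have $M_K\ge y_0-C_2s$.
\end{proof}

Put $\gamma_*=2\sqrt{\ell/\Sigma}\in[\gamma_K,\gamma_k]$, so that $\gamma_*^2\Sigma/2=2\ell$. If $\IP(M_k\ge a)\ge e^{-Q}$ with $Q\le\ell$, then $F(y_0)=1$ forces $J(y_0-a)\ge2\ell-Q$. Hence
\begin{equation}\label{eq:speed}
y_0\ge a+\gamma_*\Sigma-CQ.
\end{equation}

\subsection{Iteration and tightness}
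Proving tightness by controlling the slope of a tail under a recursion is an idea of Bramson and Zeitouni \cite{BZ}. Here the recursion holds only up to factors $e^{Cs}$, so we apply it on blocks of decreasing length. Call level $k$ \emph{$(Q,\eta)$-steep at $a$} if
\[
\IP(M_k\ge a)\ge e^{-Q}\quad\text{and}\quad\IP(M_k\ge a+y)\le e^{Q-(\gamma_k-\eta)y}\quad\text{for all }y\ge0.
\]

\begin{lemma}\label{lem:steep}
There is a constant $C_3$ with the following property. Suppose that level $k$ is $(Q,\eta)$-steep, that $4\eta\le\eta'\le\gamma_n/2$, and that $\ell\eta'^2\ge C_3(Q+\log\ell)$. Then level $K=k+\ell$ is $(Cs(\ell),\eta')$-steep.
\end{lemma}
\begin{proof}
Let level $k$ be steep at $a$. Put $\gamma=\gamma_*-\eta$, $\gamma'=\gamma_*-\eta'$ and $y_1=y_0-\gamma'\Sigma$. By \eqref{eq:speed}, $y_1-a\ge\eta'\Sigma-CQ$. We bound $F(y_0+y)$ for $y\ge0$.

On $\{M_k\le y_1\}$ we have $J(y_0+y-M_k)\ge J(y_0-M_k)+\gamma'y$ by convexity. This event therefore contributes at most $e^{-\gamma'y}$. On the complement, take $\gamma'$ in the supremum defining $J$. The contribution is then at most $e^{-\gamma'y}$ times
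\begin{align*}
e^{2\ell-\gamma'^2\Sigma/2}\,\IE\big[e^{\gamma'(M_k-y_1)};M_k>y_1\big]
&\le\frac\gamma{\gamma-\gamma'}\,e^{2\ell-\gamma'^2\Sigma/2+Q-\gamma(y_1-a)}\\
&\le C\ell\,e^{CQ-\Sigma\eta'(\eta'/2-\eta)}\le1.
\end{align*}
Thus $F(y_0+y)\le2e^{-\gamma'y}$. Since $\gamma'\ge\gamma_K-\eta'$, Proposition \ref{prop:block} gives steepness at $y_0-Cs$.
\end{proof}

\begin{proposition}\label{prop:tight}
Let $\bar m$ be a median of $M_n$. Then $M_n-\bar m$ is tight, and $\bar m=2\sum_{i<n}\sigma_i+O(n^{1-c_1/2})$. For every small $\eta>0$, all integers $t\ge C_\eta$ and all $w\in\R$,
\begin{equation}\label{eq:tail}
\limsup_{N\to\infty}\IP\big(M_{n-t}\ge\bar m+\sigma(w-2t)\big)\le\exp\big(C_\eta t^{1-c_1}-(2-\eta)w\big).
\end{equation}
\end{proposition}
\begin{proof}
\textbf{First step: a rough bound.} Consider blocks of length $\ell\asymp\sqrt n$, for which $s\asymp n^{(1-c_1)/2}$. Suppose that $\IP(M_k\ge a+y)\le e^{-\gamma_ky}$ for all $y$. Then $\IE e^{\gamma_K(M_k-a)}\le\gamma_k/(\gamma_k-\gamma_K)\le Cn$. Since $\gamma_K^2\Sigma/2\le2\ell$, we get $F(y)\le Cne^{4\ell-\gamma_K(y-a)}$. By \eqref{eq:up}, the assumed bound holds at level $K$ with $a$ replaced by $a+2\sigma_K\ell+Cs$.

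In the other direction, \eqref{eq:low} and \eqref{eq:speed} propagate the bound $\IP(M_k\ge a)\ge e^{-Cs}$, with $a$ replaced by $a+\gamma_*\Sigma-Cs$. Both $2\sigma_K\ell$ and $\gamma_*\Sigma$ equal $2\sum_{i=k}^{K-1}\sigma_i+O(1)$. Starting from $M_0=0$, we find that each level $k\in[n/2,n]$ is $(Q_0,0)$-steep at a point $2\sum_{i<k}\sigma_i+O(Q_0)$, where $Q_0=Cn^{1-c_1/2}$.

\textbf{Second step: iteration.} Put $\delta=c_1/16$ and
\[
\ell_1=\lceil n^{1-c_1/4}\rceil,\qquad\ell_{i+1}=\lceil\ell_i^{1-\delta}\rceil,\qquad\eta_i=\ell_i^{-\delta/4},\qquad Q_i=C\ell_i^{1-2\delta},
\]
with $\eta_0=0$. Stop at the last $\ell_i$ that exceeds a large constant $\ell_*$; this last length is at most $\ell_*^2$. We have $s(\ell_i)\le C\ell_i^{1-2\delta}$ and $\sum_i\ell_i=o(n)$. For $\ell_*$ large, $\eta_i\ge4\eta_{i-1}$ and $\ell_i\eta_i^2\ge C_3(Q_{i-1}+\log\ell_i)$. So Lemma \ref{lem:steep} applies successively to blocks of lengths $\ell_1,\ell_2,\dots$. We conclude that for each $\eta>0$ there is $Q$, independent of $N$, such that every level $k\in[3n/4,n]$ is $(Q,\eta/\sigma)$-steep at some $a_k$.

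\textbf{Third step: conclusion.} Let $k=n-\ell$, with $\ell$ fixed and large in terms of $Q$. Steepness and \eqref{eq:up} give
\[
\IP(M_n\ge a_k+y)\le C_\ell e^{-\gamma_ny/2}.
\]
Let $f$ be $1$-Lipschitz with $\1_{[a_k,\infty)}\le f\le\1_{[a_k-1,\infty)}$. Sum $f(M_k(\Lambda))$ over the separated family of boxes used in Proposition \ref{prop:block}. The sum has mean at least $ce^{2\ell-Q}$, and variance at most $Ce^{2\ell}$ by Theorem \ref{th:tech}(iii). So some box has $M_k(\Lambda)\ge a_k-1$, except with probability $Ce^{2Q-2\ell}$. Since $\sup_{[-1,1]^2}|X_\ell^N|$ is tight, we get $\IP(M_n\le a_k-C_\ell)\le1/\ell$.

These two bounds show that $|\bar m-a_k|\le C_\ell$ and that $M_n-\bar m$ is tight. Using a single value of $\ell$, they also give
\[
\IP(M_n\ge\bar m+y)\le Ce^{-\gamma_ny/2}.
\]
Together with the first step, this locates $\bar m$. Comparing it with \eqref{eq:low} and \eqref{eq:speed} for $\ell=t$ gives $a_{n-t}\le\bar m-2\sigma t+Ct^{1-c_1}$ for large $N$. Steepness at level $n-t$ now gives \eqref{eq:tail}.
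\end{proof}

\subsection{Subsequential limits}
The upper semicontinuous functions $\R^2\to[-\infty,\infty]$ form a compact metrizable space under hypo-convergence, see \cite{Mol}. In this topology, $f_N\to f$ means that $\limsup_N\sup_Df_N\le\sup_Df$ for compact $D$, and $\liminf_N\sup_Df_N\ge\sup_Df$ for open $D$.

Along a subsequence, the upper semicontinuous version of $H_N-\bar m/\sigma$ converges in law to some $\h$, jointly with $X^N_t\to X_t$ for all integers $t$. We fill in $X_t$ at non-integer times according to its conditional law, using independent randomness. Let $\mathcal X_t=\sigma(X_s,s\le t)$, and put
\[
\h_t=\h-X_t,\qquad Y_t=2t-X_t.
\]
For an integer $t$, let $\mathcal D_t$ be the division of $\mathcal S=[0,1]^2$ into $\lceil e^t\rceil^2$ equal closed squares. For $D\in\mathcal D_t$, let $z_D$ be its center and let $\m_D=\sup_D\h_t+2t$. Then
\begin{equation}\label{eq:hm}
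\h(z)\le\m_D-Y_t(z)\quad\text{for }z\in D,
\end{equation}
with equality at a maximizer of $\h_t$. The limit has the following properties, for integers $t$.
\begin{itemize}
\item[(P1)] The pair $(\h,X_\cdot)$ is stationary in space, and $\sup_{[-1,1]^2}\h\in\R$ a.s.
\item[(P2)] The pair $(\h_t,(X_u-X_t)_{u\ge t})$ is independent of $\mathcal X_t$.
\item[(P3)] $\IP(\m_D\ge w)\le\exp(C_\eta t^{1-c_1}-(2-\eta)w)$ for $t\ge C_\eta$.
\item[(P4)] Let $\psi(y)=1\wedge e^{20y}$. If $\mathrm{dist}(D,D')\ge300e^{-t}$, then for all $w,w'$,
\[\IE[\psi(\m_D-w)\psi(\m_{D'}-w')]\le C\,\IE\psi(\m_D-w)\,\IE\psi(\m_{D'}-w').\]
\item[(P5)] Given $\mathcal X_\infty$, the restrictions of $\h$ to disjoint compact sets are independent.
\end{itemize}
The first four follow from Proposition \ref{prop:tight} and Theorem \ref{th:tech}(iii),(iv). To pass an inequality about suprema over compact sets to the limit, apply it to their $\eps$-neighborhoods. These suprema converge in law for all but countably many $\eps$, and one then lets $\eps\downarrow0$.

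For (P5), take bounded Lipschitz functions of finitely many suprema of $\h$ over compact subsets of the two sets. By (P2) and the second bound in Theorem \ref{th:tech}(iii), their covariance given $\mathcal X_t$ is at most $Ce^{4t}\exp(-ce^t)$. Now let $t\to\infty$.

We will show that (P1)--(P5) determine $\h$ up to an additive constant. This requires a few facts about $X$, proved in Appendix \ref{app:gauss}. For integers $1\le w\le t$, set
\begin{gather*}
O_t(z)=2e^{-t}\sup\{|\nabla X_s(z')|:s\le t,\ |z'-z|\le2e^{-t}\},\\
\alpha_w=wt^{-3/2}e^{2w-w^2/(2t)}.
\end{gather*}
Note that $\alpha_w\le e^{2w}$ and $\alpha_{w+1}\le e^3\alpha_w$.

\begin{lemma}\label{lem:gauss}
\emph{(a)} Almost surely, $\inf_{s\ge0}\inf_{\mathcal S}Y_s>-\infty$, and $\sup_{\mathcal S}O_t\le t^{2/3}$ for all large integers $t$.

\emph{(b)} There is a constant $C_4$ such that almost surely, for all large $\ell$ and all $z\in\mathcal S$, at least $\ell/3$ integers $t\in(\ell,2\ell]$ satisfy $Y_t(z)\ge3t^{1/5}$ and $O_t(z)\le C_4$.

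\emph{(c)} For large $t$ and integers $w\in[t^{1/5}/2,t]$, there are $\mathcal X_t$-measurable events $A_w(z)\subset\{w-1<Y_t(z)\le w\}$ with $\IP(A_w(z))\asymp e^{-2t}\alpha_w$ and
\[
\sum_{D,D'\in\mathcal D_t}\ \sup_{z\in D,z'\in D'}\IP(A_w(z)\cap A_{w'}(z'))\le C\alpha_w\alpha_{w'}.
\]
\end{lemma}

We also recall that Brownian motion with drift $\pm2$, killed at $0$, has transition density
\begin{equation}\label{eq:killed}
e^{\pm2(v'-v)-2\tau}q_\tau(v,v'),\qquad q_\tau(v,v')=\sqrt{\frac2{\pi\tau}}\,e^{-(v^2+v'^2)/(2\tau)}\sinh\frac{vv'}\tau.
\end{equation}

\subsection{Counting the peaks}
Call $z$ a \emph{peak} if $\h(z)>-\infty$.

\begin{lemma}\label{lem:thick}
Almost surely, every peak $z$ satisfies $Y_t(z)=o(t)$ along the integers.
\end{lemma}
\begin{proof}
By stationarity we may take $z\in\mathcal S$. The lower bound follows from Lemma \ref{lem:gauss}(a). Suppose that $Y_t(z)\ge2\eps t$ with $t$ large. By that lemma and \eqref{eq:hm}, a square $D\ni z$ satisfies $Y_t(z_D)\ge\eps t$ and $\m_D\ge Y_t(z_D)-2t^{2/3}$. By (P2), and (P3) with $\eta=\eps/4$, the expected number of such squares is at most
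\[
e^{2t+o(t)}\IE\big[e^{-(2-\eta)Y_t};Y_t\ge\eps t\big]\le e^{2t+o(t)-(\eps-\eta)\eps t}\,\IE e^{-(2-\eps)Y_t}=e^{-\eps^2t/4+o(t)}.
\]
The Borel--Cantelli lemma finishes the proof.
\end{proof}

\begin{lemma}\label{lem:finite}
For all $b>0$ and $y\in\R$, the cardinality of
\[
\mathcal P=\{z\in\mathcal S:\h(z)\ge y,\ \inf_sY_s(z)\ge-b\}
\]
has finite mean.
\end{lemma}
\begin{proof}
Fix a large $t$. Put $u(w)=\IP(\m_D\ge w)$ and $w_1=\lceil t^{1/5}\rceil$. For a number $y_*$ let $G(w)=\sum_{i=w}^t\alpha_iu(i+y_*)$. We first claim that $G(w_1)<1$ if $y_*$ is a large constant, independent of $t$.

Suppose that $G(w_1)\ge1$. Let $w_0$ maximize $e^{10w}G(w)$ over $1\le w\le w_1$. Since $G(w)\le G(w_1)+Ce^{2w_1}$, we have $w_0\ge w_1/2$. Also $G(w_0)\ge1$. Choose $ce^{2t}$ squares of $\mathcal D_t$ at mutual distance at least $300e^{-t}$. In each, choose a maximizer $z_D^*$ of $\h_t$ as a measurable function of $\h_t$. Let
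\[
T=\sum_D\sum_{w=w_0}^t\1_{A_w(z_D^*)}\1_{\m_D\ge w+y_*}.
\]
By (P2) and Lemma \ref{lem:gauss}(c), $\IE T\asymp G(w_0)$. Using also (P4), we get $\IE T^2\le\IE T+C\tilde G^2$, where
\begin{align*}
\tilde G=\sum_{w=w_0}^t\alpha_w\IE\psi(\m_D-w-y_*)&\le C\sum_{i\ge0}e^{-20i}\sum_{w=w_0}^t\alpha_wu(w-i+y_*)\\
&\le C+C\sum_{i\ge0}e^{-17i}G((w_0-i)\vee1)\le CG(w_0).
\end{align*}
Hence $\IP(T>0)\ge c$, with $c$ independent of $t$ and $y_*$. But $T>0$ implies $\sup_{\mathcal S}\h\ge y_*$. For large $y_*$ this contradicts (P1), and the claim is proved. Shifting the index, we deduce that for every $y'$ and all large $t$,
\begin{equation}\label{eq:sumbound}
\sum_{2t^{1/5}\le w\le t/2}\alpha_wu(w+y')\le C_{y'}.
\end{equation}

Now let $T_t$ count the squares $D\in\mathcal D_t$ such that
\[
\min_{s\le t}Y_s(z_D)\ge-b-C_4,\quad 2t^{1/5}+1\le Y_t(z_D)\le t/2,\quad\m_D\ge Y_t(z_D)+y-C_4.
\]
By \eqref{eq:killed}, the first condition and $Y_t(z_D)\in[w,w+1]$ hold together with probability at most $C_be^{-2t}\alpha_w$. So (P2) and \eqref{eq:sumbound} give $\IE T_t\le C_{b,y}$.

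Let $z\in\mathcal P$ and let $\ell$ be large. By Lemma \ref{lem:gauss}(b), Lemma \ref{lem:thick} and \eqref{eq:hm}, a square containing $z$ is counted in $T_t$ for at least $\ell/3$ values of $t\in(\ell,2\ell]$. Distinct points eventually lie in distinct squares. Therefore
\[
|\mathcal P|\le3\liminf_{\ell\to\infty}\frac1\ell\sum_{\ell<t\le2\ell}T_t,
\]
and Fatou's lemma applies.
\end{proof}

\subsection{Proof of Theorem \ref{th:max}}
By Lemmas \ref{lem:finite} and \ref{lem:gauss}(a), the sum over peaks $\Xi=\sum_z\delta_{(z,\h(z))}$ is a locally finite point process on $\R^2\times\R$. We compute its intensity given $\mathcal X_\infty$.

Fix $b>0$. For a peak $z$, put
\[
\xi_s(z)=b+\h(z)+Y_s(z)=b+\h_s(z)+2s.
\]
For an integer $t$, let $\lambda_t$ be the intensity measure of the values $\xi_t(z)$, taken over the peaks $z\in[0,1)^2$ with $\xi_s(z)>0$ for all $s\ge t$. By (P2), these peaks and values are independent of $\mathcal X_t$. Given them, each path $(\xi_{t-s}(z))_{s\le t}$ is a Brownian motion with drift $-2$. So for integers $0\le j<t$,
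\begin{equation}\label{eq:entrance}
\lambda_j(dv')=dv'\int e^{2(v-v')-2(t-j)}q_{t-j}(v,v')\,\lambda_t(dv).
\end{equation}
By Lemma \ref{lem:finite}, $\lambda_0$ is locally finite. By \eqref{eq:entrance}, so is each $\lambda_t$ on $(0,\infty)$.

Fix $j$ and a compact interval $I\subset(0,\infty)$. By Lemma \ref{lem:thick} and dominated convergence, the contribution of $v>\eps t$ to $\lambda_j(I)$ tends to $0$ as $t\to\infty$. For $v\le\eps t$ and $v'\in I$, \eqref{eq:killed} gives $q_{t-j}(v,v')=(1+O(\eps)+o(1))\,v'q_t(v,1)$. Hence
\[
\lambda_j(I)=(1+O(\eps)+o(1))\,\kappa_{t,\eps}\,e^{2j}\int_Ive^{-2v}dv+o(1),
\]
where $\kappa_{t,\eps}$ depends on neither $j$ nor $I$. Letting $t\to\infty$ and then $\eps\to0$, we find $\kappa_b\in[0,\infty)$ such that $\lambda_j(dv)=\kappa_be^{2j}ve^{-2v}dv$ for all $j$.

Let $\Xi_b$ be the part of $\Xi$ on which $\xi_s>0$ for all $s\ge0$. By (P2) and stationarity,
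\begin{multline*}
\IE[\Xi_b(dz,dy)|\mathcal X_j]\\=\kappa_be^{-2(b+y)}\,(b+y+Y_j(z))\,e^{2X_j(z)-2j}\,\1_{\min_{s\le j}Y_s(z)>-b-y}\,dz\,dy.
\end{multline*}
Integrate against a nonnegative $f\in C_c(\R^2\times\R)$. Consider the $\mathcal X_\infty$-measurable event that $Y_s(z)>-b-y$ for all $s\geq0$ and all $(z,y)$ in the support of $f$. On this event $\Xi_b(f)=\Xi(f)$, and letting $j\to\infty$ gives
\[
\IE[\Xi(f)|\mathcal X_\infty]=\kappa_be^{-2b}\int f(z,y)\,\mu'(dz)\,e^{-2y}dy.
\]
Here we used martingale convergence and the vanishing of $\mu^\gamma$ at $\gamma=2$. By Lemma \ref{lem:gauss}(a), these events increase to an event of probability one as $b\to\infty$. Since $\Xi\ne0$ by (P1), $\kappa_be^{-2b}$ equals a constant $2\kappa\in(0,\infty)$ for all large $b$. Thus
\begin{equation}\label{eq:intensity}
\IE[\Xi(dz,dy)|\mathcal X_\infty]=\kappa\,\mu'(dz)\,2e^{-2y}dy.
\end{equation}

Since $\Xi(\{z\}\times\R)\le1$ for all $z$, \eqref{eq:intensity} shows that $\mu'$ has no atoms. Given $\mathcal X_\infty$, $\Xi$ is therefore a marked point process with no fixed atoms, and by (P5) it has independent increments. Such a process is Poisson \cite[Theorem 12.10]{Kall}. By stationarity, $\mu'$ a.s.\ does not charge the boundary of a given rectangle. So suprema over rectangles converge along our subsequence, and
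\[
\IP\Big(\sup_{D_i}\h\le y_i\text{ for all }i\Big)=\IE\exp\Big(-\kappa\sum_ie^{-2y_i}\mu'(D_i)\Big).
\]
Finally, $\bar m$ is a median of $M_n$, so $\IE\exp(-\kappa\mu'([-1,1]^2))=1/2$. This determines $\kappa$ independently of the subsequence. The theorem holds with $m_N=\bar m/\sigma+\frac12\log\kappa$, and \eqref{eq:mN} follows from Proposition \ref{prop:tight}. \qed

\section{Tilted measures - Proof of Theorem \ref{th:tech}}\label{sec:tech}
\subsection{A priori estimates on the overlap}
Let $g_\tau(y)=(1+\tau)^{-1}e^{-c|y|^2/(1+\tau)}$. In Appendix \ref{app:p2p} we deduce from \eqref{eq:LZ} that, for all $p$ and $0\le s\le t\le N$,
\begin{equation}\label{eq:apriori}
\|Z_{s,t}(x)^{\pm1}\|_p\le C_p,\qquad\|Z_{s,t}(x,y)\|_p\le C_p\,g_{t-s}(y-x).
\end{equation}
For a probability measure $\nu$, write $Z_{s,t}(\nu,y)$ and $Z_{s,t}(\nu)$ for the averages over $x\sim\nu$. For the polymer started from $\nu$ at time $s$, define the marginals, the endpoint law and the overlap by
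\[
\pi_{u,T}(w)=\frac{Z_{s,u}(\nu,w)Z_{u,T}(w)}{Z_{s,T}(\nu)},\qquad\rho_t=\pi_{t,t},\qquad I_t=|\rho_t|_2^2\le1.
\]
By \eqref{eq:apriori} and the inequalities of Jensen and H\"older,
\begin{equation}\label{eq:I}
\|\pi_{u,T}(w)\|_p\le C_p\,\nu*g_{u-s}(w),\qquad\|I_t\|_p\le C_p\min\big(|\nu|_2^2,(1+t-s)^{-1}\big).
\end{equation}
It\^o's formula gives the classical decomposition (see \cite{Comets})
\begin{equation}\label{eq:ito}
\beta^{-1}\log Z_{s,t}(\nu)=\sum_w\int_s^t\rho_u(w)\,dB_w(u)-\frac\beta2\int_s^tI_u\,du.
\end{equation}
The Malliavin derivative of the partition function is $\nabla_{u,w}Z_{s,t}(x,y)=\beta Z_{s,u}(x,w)Z_{u,t}(w,y)$. Hence that of $\beta^{-1}\log Z_{s,t}(\nu)$ is $\pi_{u,t}(w)$. We use the Poincar\'e inequality $\mathrm{Var}\,F\le\sum_w\int\|\nabla_{u,w}F\|_2^2\,du$. We also use the local limit theorem for $p_i(y)=\mathrm P_0(S_i=y)$:
\begin{equation}\label{eq:llt}
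p_{2i}(y)=\1_{y\in\mathbb L}\,(\pi i)^{-1}e^{-|y|^2/(2i)}+O(i^{-2}).
\end{equation}

\begin{lemma}\label{lem:overlap}
Let $\rho,\rho'$ start from $\nu,\nu'$ at time $s$, and let $\tau=t-s\ge1$. Put $a(u)=\sum_{z,z'}\nu(z)\nu'(z')p_{2\lceil u\rceil-2\lceil s\rceil}(z-z')$ and $\chi(\tau)=(1-\hat\beta^2\log\tau/\log N)^{-1}$. Then
\[
\tau\,\IE\big|\langle\rho_t,\rho_t'\rangle-\chi(\tau)a(t)\big|\le C\beta\big(1+\tau|\nu|_2^2+\tau|\nu'|_2^2\big).
\]
\end{lemma}
\begin{proof}
Let $G=\sum_yZ_{s,t}(\nu,y)Z_{s,t}(\nu',y)$, so that $\langle\rho_t,\rho_t'\rangle=G/(Z_{s,t}(\nu)Z_{s,t}(\nu'))$. By \eqref{eq:apriori}, $\tau G$ has bounded moments. Also by \eqref{eq:apriori}, the derivatives $\nabla_{u,w}$ of $\tau G$, $Z_{s,t}(\nu)$ and $Z_{s,t}(\nu')$ have $L^2$ norm at most $C\beta\,(\nu+\nu')*g_{u-s}(w)$. These three variables therefore have variance at most $C\beta^2\tau|\nu+\nu'|_2^2$. So we may replace $\langle\rho_t,\rho_t'\rangle$ by $\IE G$.

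Let $L_{u,t}=\int_u^t\1_{S_v=S'_v}dv$ for two independent walks. The identity $e^{\beta^2L_{s,t}}=1+\beta^2\int_s^t\1_{S_u=S'_u}e^{\beta^2L_{u,t}}du$ gives
\[
\IE G=a(t)+\int_s^ta(u)U(u)\,du,\qquad U(u)=\beta^2\sum_y\IE Z_{u,t}(0,y)^2\le\frac{C\beta^2}{1+t-u}.
\]
For $u\ge s+\tau/2$ we have $|a(u)-a(t)|\le C(1+t-u)\tau^{-2}$ by \eqref{eq:llt}. For all $u$ we have $a(u)\le|\nu|_2|\nu'|_2$. So replacing $a(u)$ by $a(t)$ changes $\tau\IE G$ by at most $C\beta^2(1+\tau|\nu|_2|\nu'|_2)$.

It remains to show that $1+\int_s^tU=\chi(\tau)+O(\beta^2)$. Put $z_i=\IE Z_{0,i}(0)^2$. If $i=\lceil t\rceil-\lceil u\rceil\ge1$, then $U(u)=(1+O(\beta^2))(z_i-z_{i-1})$. Hence $1+\int_s^tU=z_M+O(\beta^2)$, with $M=\lceil t\rceil-\lceil s\rceil$. Expanding over collision times, as in \cite[Section 3.3]{CZ1}, gives
\[
\sum_{i\ge1}\big((e^{\beta^2}-1)R_{\lfloor M/i\rfloor}\big)^i\le z_M-1\le\sum_{i\ge1}\big((e^{\beta^2}-1)R_M\big)^i.
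\]
Since $R_M-R_{\lfloor M/i\rfloor}\le C\log(i+1)$, both sides equal $\chi(\tau)-1+O(\beta^2)$.
\end{proof}

The next lemma turns bounds on fixed moments into bounds on moments of order $\sqrt{\log N}$.

\begin{lemma}\label{lem:exp}
For every $A>0$, with $\tau=t-s$,
\[
\IE e^{A\int_s^tI_udu}+\IE e^{A\beta^{-1}|\log Z_{s,t}(\nu)|}\le C_A(1+\tau|\nu|_2^2)^{C_A}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:ito}, the Cauchy--Schwarz inequality and the exponential martingale, it is enough to bound the first term.

We claim that there is $C_*$, \emph{independent of $p$}, such that $\|I_t\|_p\le C_*/\tau$ for all $\nu,s,t$, once $N\ge N_0(p)$. This is trivial for $\tau\le2$. Otherwise, apply Lemma \ref{lem:overlap} conditionally from time $s+\tau/2$, and use \eqref{eq:I}. We get $\IE(\tau I_t-C)_+\le C\beta$. Since $\|\tau I_t\|_{2p}\le C_p$, interpolation gives $\|(\tau I_t-C)_+\|_p\to0$. This proves the claim. By the Markov property, it also holds conditionally on the past.

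Let $b\ge2$ be an integer and $p=2b$. For $s<u_1<\dots<u_{bJ}<t$ with $J\ge2$, group the indices by their residue modulo $p$. H\"older's inequality, successive conditioning within each group, and \eqref{eq:I} give
\[
\IE\prod_iI_{u_i}\le(C_p|\nu|_2^2)^p\prod_{i>p}\frac{C_*}{u_i-u_{i-p}}.
\]
To integrate this, rescale $[s,t]$ to $[0,1]$ and put $d_j=u_{jb}-u_{(j-1)b}$. For $(j-1)b<i\le jb$ with $j\ge3$, we have $u_i-u_{i-p}\ge d_{j-1}+u_i-u_{(j-1)b}$. Moreover,
\[
\int_{0<v_1<\dots<v_b}\frac{v_b^{1-b}\,dv}{\prod_i(d+v_i)}=\frac{d^{1-b}}{(b-1)!}\int_0^\infty\Big(\frac{\log(1+v)}v\Big)^{b-1}\frac{dv}{1+v}\le\frac{2d^{1-b}}{(b-1)!}.
\]
Insert the factor $d_J^{1-b}\ge1$, and integrate out the blocks $j=J,\dots,3$ in turn. The remaining integral of $d_2^{1-b}$ is at most $1$. Thus
\[
\frac1{(bJ)!}\IE\Big(A\int_s^tI_udu\Big)^{bJ}\le(AC_p\tau|\nu|_2^2)^p\Big(\frac{2(AC_*)^b}{(b-1)!}\Big)^{J-2}.
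\]
Choose $b$ so that the last ratio is at most $1/2$. Then sum over $J$, using $e^x\le C_b\sum_{J\ge0}x^{bJ}/(bJ)!$ for $x\ge0$, and \eqref{eq:I} for $J=1$.
\end{proof}

\subsection{Regularity of the polymer measure}
Introduce the dual norms
\[
|\nu|_{k,a}^2=r_k^2\sum_y\nu(y)^2e^{|y-a|/r_k},\qquad(|f|^*_{k,a})^2=r_k^{-2}\sum_yf(y)^2e^{-|y-a|/r_k},
\]
so that $\nu(f)\le|\nu|_{k,a}|f|^*_{k,a}$. For a probability measure, $|\nu|_{k,a}\ge c$. Moving $a$ by $O(r_k)$ changes the norms by bounded factors. Since $2/r_{k+1}<1/r_k$, Minkowski's inequality shows that for $p\ge2$,
\begin{equation}\label{eq:dual}
\|f(y)\|_p\le\eps\,e^{|y-a|/r_{k+1}}\text{ for all }y\quad\Longrightarrow\quad\big\||f|^*_{k,a}\big\|_p\le C\eps.
\end{equation}

\begin{lemma}\label{lem:contract}
Fix $a$, a time $u\in[t_{k+1},e^2t_{k+1}]$ and $T\in[u,N]$. There is a variable $\Theta$, depending only on the noise after time $t_k$, with $\|\Theta\|_p\le C_p$, such that
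\[
|\pi_{u,T}|_{k+1,a}\le\Theta\,|\nu|_{k,a}^{3/4}
\]
simultaneously for all initial laws $\nu$ at time $t_k$.
\end{lemma}
\begin{proof}
By Jensen's inequality, $\pi_{u,T}(w)^2\le\nu(Z_{t_k,u}(\cdot,w)^2)\,Z_{u,T}(w)^2\,\nu(Z_{t_k,T}^{-4})^{1/2}$. Hence
\[
|\pi_{u,T}|_{k+1,a}^2\le\nu(f)\,\nu(Z_{t_k,T}^{-4})^{1/2}\le|\nu|_{k,a}^{3/2}\,|f|^*_{k,a}\big(|Z_{t_k,T}^{-4}|^*_{k,a}\big)^{1/2},
\]
where $f(z)=r_{k+1}^2\sum_wZ_{t_k,u}(z,w)^2Z_{u,T}(w)^2e^{|w-a|/r_{k+1}}$. By \eqref{eq:apriori}, $\|f(z)\|_p\le C_pe^{|z-a|/r_{k+1}}$. Now apply \eqref{eq:dual}.
\end{proof}

Below we write $\delta_p(d)=e^{-d/2}+(1\wedge\beta e^{2d})^{c_p}$, where $c_p>0$ may change from line to line.

\begin{lemma}\label{lem:bracket}
Let $j<k<n$ and $d=k-j$. Let $\rho,\rho'$ start at time $t_j$ from laws $\nu,\nu'$ carried by the same parity class. Then, with $v=|\nu|_{j,x}+|\nu'|_{j,x'}$,
\[
\Big\|\int_{t_k}^{t_{k+1}}\langle\rho_t,\rho_t'\rangle\,dt-c_k(x,x')\Big\|_p\le C_p\,v^2\,\delta_p(d)^2.
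\]
\end{lemma}
\begin{proof}
Apply Lemma \ref{lem:overlap} with $s=t_j$. Its right side is at most $C\beta e^{2d}v^2$. We have $\nu(|\cdot-x|)\le Cvr_j$, and likewise for $\nu'$. So \eqref{eq:llt} gives $t\,a(t)=\pi^{-1}e^{-|x-x'|^2/(2t)}+O(ve^{-d})$. Also $\chi(\tau)=\pi\sigma_k^2/2+O(1/n)$. The random error in Lemma \ref{lem:overlap} has bounded moments by \eqref{eq:I}, so we can interpolate from $L^1$ to $L^p$. It remains to integrate over $t=r_u^2$.
\end{proof}

Put $v_k(A)=\max_{x\in A}|\rho^x_{t_k}|_{k,x}$, where $\rho^x$ starts from $x$ at time $0$. The next lemma controls all starting points in a box at once. It uses convexity in place of chaining; a related use of Jensen's inequality appears in \cite{CNZ}.

\begin{lemma}\label{lem:cont}
Let $j<k<n$, $d=k-j$ and $A\subset\Lambda_j(a)$. There are variables $\lambda_0,\Theta$, depending only on the noise after time $t_j$, with $\|e^{|\lambda_0|}\|_p\le C_p$ and $\|\Theta\|_p\le C_p\delta_p(d)$, such that
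\[
\max_{x\in A}e^{8\Gamma|\Delta_k(x)-\lambda_0|}\le1+v_j(A)^2\,\Theta.
\]
\end{lemma}
\begin{proof}
For $z$ in the parity class occupied at time $t_j$, put
\[
\lambda(z)=\beta^{-1}\log\big(Z_{t_j,t_{k+1}}(z)/Z_{t_j,t_k}(z)\big).
\]
Let $\lambda_0=\lambda(z_0)$, where $z_0$ is in that class and $|z_0-a|\le1$. Conditioning at time $t_k$, Lemma \ref{lem:exp} and \eqref{eq:I} give $\|e^{|\lambda(z)|}\|_p\le C_p$. We claim that
\[
\|\lambda(z)-\lambda_0\|_p\le C_p(1+|z-a|/r_j)\,\delta_p(d).
\]
This is clear for $d=1$. For $d\ge2$, apply Lemma \ref{lem:bracket} conditionally from time $t_{j+1}$ to the polymers started at $z$ and $z_0$. Their norms at that time, centered at $z$ and $z_0$, have bounded moments by \eqref{eq:I}. Also $\sigma_k^2-c_k(z,z_0)\le C|z-z_0|^2/r_k^2$. So the martingale part of $\lambda(z)-\lambda_0$ in \eqref{eq:ito} has a bracket of $L^p$ norm at most $C_p(\delta_p(d)^2+|z-z_0|^2/r_k^2)$. The drift is $O(\beta)$ in $L^p$. The claim follows from Burkholder's inequality. By the exponential moments of $\lambda$, the function $f(z)=e^{8\Gamma|\lambda(z)-\lambda_0|}-1$ satisfies the same bound.

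For $x\in A$, write $\nu=\rho^x_{t_j}$ and $Z=Z_{t_j,t_k}(\cdot)$. Then $e^{\beta\Delta_k(x)}=\nu(Ze^{\beta\lambda})/\nu(Z)$ is an average of $e^{\beta\lambda}$. The functions $u\mapsto u^{\pm8\Gamma/\beta}$ are convex, so
\[
e^{8\Gamma|\Delta_k(x)-\lambda_0|}-1\le\frac{\nu(Zf)}{\nu(Z)}\le\nu(Zf)\,\nu(1/Z)\le|\nu|_{j,a}^2\,|Zf|_{j,a}^*\,|1/Z|^*_{j,a}.
\]
The last two factors do not depend on $x$, and \eqref{eq:dual} bounds their moments.
\end{proof}

\subsection{The induction over scales}
Put $\bar\Delta_k(A)=\max_{x\in A}|\Delta_k(x)|$, and define
\[
V_k(A)=\max\Big\{v_k(A),\ \IE\big[e^{8\Gamma\bar\Delta_k(A)}\bigm|\F_k\big]^{1/4}\Big\}.
\]
The structural properties listed in Theorem \ref{th:tech} are immediate. Suppose that $A$ is covered by $b_k$ $k$-boxes. In each box, apply Lemma \ref{lem:contract}, and Lemma \ref{lem:cont} with $d=1$. This gives, for $V_k=V_k(A)$ and all $p$,
\begin{equation}\label{eq:H1}
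\IE[V_{k+1}^p|\F_k]^{1/p}\le C_p\,b_k\,V_k^{3/4}.
\end{equation}
If $U_k>0$ is adapted and $|\log(U_{k+1}/U_k)|\le\Gamma\bar\Delta_k(A)$, then
\begin{equation}\label{eq:H2}
\IE[(U_{k+1}/U_k)^{\pm4}|\F_k]\le V_k^4.
\end{equation}
Thus tilting over one scale costs a fixed power of $V_k$, while \eqref{eq:H1} gains a fraction of an arbitrarily high power. This is why regularity survives a tilt over all scales.

\begin{lemma}\label{lem:tilt}
Let $U_k>0$ and $V_k\ge1$, $k\ge k_0$, be adapted and have finite moments. Assume \eqref{eq:H1} and \eqref{eq:H2}, and that $V_{k_0}$ is deterministic. Let $d\IQ_k=U_k\,d\IP/\IE U_k$. Define $\varrho_{k_0}=V_{k_0}$ and $\varrho_{k+1}=b_k\varrho_k^{7/8}$. Then
\[
\|V_k\|_{L^p(\IQ_k)}\le C_p\varrho_k,\qquad\Big|\log\frac{\IE U_{k+1}}{\IE U_k}\Big|\le2\log(C\varrho_k),
\]
and for $j<k$,
\[
\Big\|\frac{d\IQ_k}{d\IQ_j}\Big\|_{L^2(\IQ_j)}\le\prod_{i=j}^{k-1}(C\varrho_i)^3.
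\]
\end{lemma}
\begin{proof}
Put $\xi=U_{k+1}/U_k$. For the first two bounds we use only $\IE[\xi^{\pm2}|\F_k]\le V_k^4$. Let $p\ge32$ and $a_k=\|V_k\|_{L^p(\IQ_k)}$. Given $\F_k$, the measures $\IQ_k$ and $\IP$ agree. Jensen's inequality gives $a_k^{-2}\le\IQ_k[\xi]\le a_k^2$. By the conditional Cauchy--Schwarz inequality and \eqref{eq:H1},
\[
a_{k+1}^p=\frac{\IQ_k[\xi V_{k+1}^p]}{\IQ_k[\xi]}\le(C_pb_k)^p\,a_k^{3p/4+4}.
\]
So $a_{k+1}\le C_pb_ka_k^{7/8}$, and the first two bounds follow.

Now let $\tilde U_i=U_i$ for $i\le j$ and $\tilde U_i=U_i^2/U_j$ for $i>j$. By \eqref{eq:H2}, the argument above applies to $\tilde U$ as well. The square of the norm in the third bound equals $(\IE\tilde U_k/\IE\tilde U_j)(\IE U_j/\IE U_k)^2$. Apply the second bound to both factors.
\end{proof}

\subsection{Proof of Theorem \ref{th:tech}}
\textbf{Part (i).} We work given $\F_{k_0}$. Apply Lemma \ref{lem:tilt} with $A=\bigcup_iA_i$, $b_k=m$, and $U_K$ the exponential in the definition of $\Phi_K$. Then $\log\varrho_k\le C+(7/8)^{k-k_0}\log V$, and $|\eps_k|\le C+2\log\varrho_k$. This settles the levels with $k<k_0+\log V$ or $k\le k_0+1$.

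For the other levels, put $d=\lfloor\min\{(k-k_0)/2,\iota\log n\}\rfloor$, with $\iota>0$ to be chosen, and $j=k-d$. Since $j-k_0\ge\frac12\log V$, we have $\varrho_i\le C$ for all $i\ge j$. Let $\mathcal M$ be the martingale part of $\sum_i\gamma_{i,k}\Delta_k(x_i)$ in \eqref{eq:ito}. Put $\mathcal E=e^{\mathcal M-\langle\mathcal M\rangle/2}$ and $\Sigma=\sum_{i,i'}\gamma_{i,k}\gamma_{i',k}c_k(x_i,x_{i'})$. Define $\zeta$ by
\[
e^{-\Sigma/2}\,U_{k+1}/U_k=\mathcal Ee^\zeta.
\]
Thus $\zeta$ is the sum of $(\langle\mathcal M\rangle-\Sigma)/2$, of the drift terms in \eqref{eq:ito}, and of $\sum_i\gamma_{i,k}(\max_{A_i}\Delta_k-\Delta_k(x_i))$. Lemmas \ref{lem:bracket} and \ref{lem:cont} give
\[
\IE[|\zeta|^{2p}|\F_j]^{1/(2p)}\le C_pV_j^2\delta_p(d).
\]
By Lemma \ref{lem:tilt} and the Cauchy--Schwarz inequality,
\[
\|\zeta\|_{L^p(\IQ_k)}\le e^{Cd/p}\|\zeta\|_{L^{2p}(\IQ_j)}\le C_pe^{Cd/p}\delta_p(d),
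\]
where $C$ does not depend on $p$. Fix $p\ge2$ with $C/p\le1/4$, and then take $\iota$ small. We get $\|\zeta\|_{L^2(\IQ_k)}\le C(n^{-c_0}+e^{-c_0(k-k_0)})$.

Finally, $\IQ_k[\mathcal E]=1$. Both $\mathcal E$ and $\mathcal Ee^\zeta$ are bounded in $L^2(\IQ_k)$, by Lemma \ref{lem:exp}, \eqref{eq:H2} and Lemma \ref{lem:tilt}. Therefore
\[
|e^{\eps_k}-1|=|\IQ_k[\mathcal E(e^\zeta-1)]|\le\IQ_k[|\zeta|(\mathcal E+\mathcal Ee^\zeta)]\le C\|\zeta\|_{L^2(\IQ_k)}.
\]
As $|\eps_k|\le C$, this proves (i).

\textbf{Part (ii).} Denote the level by $K$. Apply Lemma \ref{lem:tilt} with $k_0=0$, $U_k=F(h_k|_A)$ and $b_k=Ce^{2(K-k)}$, for $k\le K$. Since $V_0\le Ce^{2K}$, the recursion gives
\begin{equation}\label{eq:rho}
\varrho_k\le Ce^{C(K-k)}.
\end{equation}
The case $k=K$ proves (ii).

\textbf{Part (iii).} Again denote the level by $K$. For $\vartheta\in[0,1]$, let $B^\vartheta$ be a copy of the environment having correlation $\vartheta$ with $B$. Let $\Psi(\vartheta)=\IE[F(B)F'(B^\vartheta)]$. The gradient of a $\Gamma$-Lipschitz function has $\ell^1$ norm at most $\Gamma$. So Gaussian integration by parts gives
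\[
|\Psi'(\vartheta)|\le\Gamma^2\,\IE[F(B)F'(B^\vartheta)\,\mathcal O],\qquad\mathcal O=\int_0^{t_K}\max_{x\in A,\,x'\in A'}\langle\pi^x_{u,t_K},\tilde\pi^{x'}_{u,t_K}\rangle\,du,
\]
where $\pi^x$ and $\tilde\pi^{x'}$ are the polymer marginals in the two environments.

For $u\le t_1<e^4$ these marginals have disjoint supports. For $u\in[t_{j+1},t_{j+2}]$ we use
\[
\langle\pi,\tilde\pi\rangle\le r_{j+1}^{-2}\,e^{-|x-x'|/(2r_{j+1})}\,|\pi|_{j+1,x}\,|\tilde\pi|_{j+1,x'}
\]
and Lemma \ref{lem:contract}. Work in the joint filtration of the two environments, and put $V_j=V_j(A;B)+V_j(A';B^\vartheta)$. We obtain
\[
\mathcal O\le\sum_{j\le K-2}\exp\big(-Re^{K-j-1}/2\big)\,V_j^{3/2}\,\Theta_j,
\]
where $\Theta_j$ is independent of the past at time $t_j$ and $\|\Theta_j\|_2\le Ce^{4(K-j)}$.

The weights $U_k=F(h_k|_A;B)\,F'(h_k|_{A'};B^\vartheta)$ and these $V_k$ satisfy \eqref{eq:H1} and \eqref{eq:H2}, and \eqref{eq:rho} holds. By Lemma \ref{lem:tilt}, $\IQ_K[V_j^{3/2}\Theta_j]\le e^{C(K-j)^2}$. Summing over $j$ gives $|\Psi'/\Psi|\le\Gamma^2\,\IQ_K[\mathcal O]\le Ce^{-cR}$. Integrating in $\vartheta$ proves the first claim. For the second, $|\Psi'|\le\IE\mathcal O$. We bound this by a sum over the $b^2$ pairs of boxes, and use the same estimate with $U_k=1$.

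\textbf{Part (iv).} By (ii) with $F=1$, $V_j(\Lambda)$ has bounded moments for every $j$-box $\Lambda$. Apply Lemma \ref{lem:bracket}, letting $N\to\infty$ and then $d\to\infty$. It shows that the brackets of the martingale parts of $X_i^N(z)$, $i\le\ell$, converge in probability to the covariances of the $X_i(z)$. The drifts in \eqref{eq:ito} tend to $0$. The martingale central limit theorem, applied given $\F_{n-\ell}$, yields convergence of finite dimensional laws and asymptotic independence.

By Lemma \ref{lem:cont}, the oscillation of $\Delta_k$ on a $(k-d)$-box has sixth moment at most $Ce^{-3d}+o(1)$ as $N\to\infty$. For $k\ge n-\ell$, a macroscopic compact set is covered by $C_\ell e^{2d}$ overlapping such boxes. A union bound gives asymptotic equicontinuity.

Finally, $\int\varphi\,(H_N-X_\ell^N)=\sum_x\varphi_xh_{n-\ell}(x)$, with $\sum_x\varphi_x^2\le C_\varphi/N$. By the Poincar\'e inequality and \eqref{eq:I}, its variance is at most $C_\varphi t_{n-\ell}/N$. \qed

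\section{Discussion and concluding remarks}\label{sec:disc}
\begin{enumerate}
\item The centering $m_N$ is explicit only up to the error in \eqref{eq:mN}. The mean of $H_N$ is itself of order $\sqrt{\log N}$, and the analogy with \cite{MZ} suggests a further correction of order $(\log N)^{1/3}$. Identifying these terms would require the next order of $\eps_k$ in Theorem \ref{th:tech}(i), which we have not computed.
\item Hypo-convergence records only the top of each cluster of high points. Our results say nothing about the shape of the clusters, or about a renormalized limit of $\mu_N^\gamma$ when $|\gamma|\ge2$.
\item The Gaussian law of the environment is used in \eqref{eq:ito}, in the Poincar\'e inequality and in the interpolation argument. The condition $\hat\beta<1$ enters through \eqref{eq:LZ} and the boundedness of $\sigma_k$. The proof does not cover other disorder laws, or the critical window of \cite{CNZ2}.
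\end{enumerate}

\appendix
\section{Proof of \eqref{eq:apriori}}\label{app:p2p}
A bound of this type is also given in \cite[Appendix A]{CNZ}. By conditional Jensen, moments of order $q\notin(0,1)$ increase with the time horizon and with $\beta$. In particular, the slightly different normalization of $\beta_N$ in \cite{LZ} is immaterial. Real times reduce to integer times: the interval $[s,\lceil s\rceil]$ contributes a log-normal factor with bounded moments, and time $t$ is obtained from $\lceil t\rceil$ by conditioning. The first bound is thus a consequence of \eqref{eq:LZ}.

For the second, let $p$ be an integer, and consider on $(\Z^2)^p$ the kernel
\[
T_a(\mathbf x,\mathbf y)=\prod_ip_1(y_i-x_i)\,\exp\Big(a\beta^2\sum_{i<j}\1_{y_i=y_j}\Big).
\]
Then $\IE\prod_iZ_{0,M}(x_i,y_i)=T_1^M(\mathbf x,\mathbf y)$. Choose an integer $b\ge2$ such that $a=b/(b-1)$ satisfies $a\hat\beta<1$. By \eqref{eq:LZ} at parameter $a\hat\beta$ and H\"older's inequality, $T_{a^2}^M1\le C$ for $M\le N$. By H\"older's inequality again,
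\[
|T_a^Mf|\le(T_{a^2}^M1)^{1/a}(T_0^M|f|^b)^{1/b},\qquad\text{so}\qquad\|T_a^M\|_{\ell^b\to\ell^\infty}\le C(1+M)^{-p/b}.
\]
The kernel $T_a^M$ is symmetric up to a bounded factor, so the same bound holds from $\ell^1$ to $\ell^a$. By the Riesz--Thorin theorem, it holds from $\ell^u$ to $\ell^v$ whenever $1/u-1/v=1/b$. Composing $b$ such maps gives $T_a^M(\mathbf x,\mathbf y)\le C(1+M)^{-p}$. Finally, $T_1^M\le(T_a^M)^{1/a}(T_0^M)^{1/b}$ entrywise. The Gaussian upper bound on $p_M$ completes the proof. \qed

\section{Proof of Lemma \ref{lem:gauss}}\label{app:gauss}
These are barrier estimates of a standard kind; part (a) is proved in \cite{DRSV} for compactly supported kernels. We give the details for our kernel. Let
\[
\zeta_i(z)=e^{-i}\sup\{|\nabla(X_s-X_{i-1})(z')|:s\in[i-1,i],\ |z'-z|\le4e^{-i}\}.
\]
For fixed $z$, these variables are i.i.d.\ by scaling, and have Gaussian tails. If $|z-z_0|\le2e^{-t}$, then
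\begin{equation}\label{eq:O}
O_t(z)\le2\sum_{i=1}^te^{i-t}\zeta_i(z_0).
\end{equation}
For fixed $z$ and $t$, let $d\tilde\IP=e^{2X_t(z)-2t}d\IP$. Then $d\IP=e^{2Y_t(z)-2t}d\tilde\IP$. Under $\tilde\IP$, $Y(z)$ is a standard Brownian motion on $[0,t]$. The field is shifted by $2K_s(z,\cdot)$, so $O_t(z)$ still has Gaussian tails, uniformly in $t$.

\textbf{Part (a).} The second claim follows from \eqref{eq:O} and a union bound over $\mathcal D_t$. For the first, let $b\ge1$. Suppose that $\inf_{\mathcal S}Y_s$ first reaches $-b$ at a time in $(t-1,t]$, at a point of $D\in\mathcal D_t$. Let $O'$ be the sum of $O_t(z_D)$ and the oscillation of $Y(z_D)$ on $[t-1,t]$. Then $Y(z_D)>-b$ on $[0,t-1]$, and $Y(z_D)\le-b+O'$ on $[t-1,t]$. Pass to $\tilde\IP$ and split according to $i=\lceil O'\rceil$. By \eqref{eq:killed}, the probability of this event is at most
\[
Ce^{-2t-2b}\sum_{i\ge1}e^{2i}\min\big(bi^2t^{-3/2},e^{-ci^2}\big)\le Cbe^{-2b}e^{-2t}t^{-5/4}.
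\]
Sum over $D$ and $t$, and let $b\to\infty$. (As in \cite{DRSV}, the existence of $\mu'$ follows from (a) and the convergence of the positive martingales $(b+Y_t)\1_{\min_{s\le t}Y_s>-b}\,e^{2X_t-2t}dz$.)

\textbf{Part (b).} By Chernoff's bound and a union bound, a.s.\ for large $\ell$ we have $\sum_{i\le2\ell}\zeta_i(z_D)\le C\ell$ for all $D\in\mathcal D_{2\ell}$. By \eqref{eq:O}, $\sum_{t\le2\ell}O_t(z)\le C\ell$ for all $z\in\mathcal S$. So for a large constant $C_4$, at most $\ell/6$ values of $t\le2\ell$ have $O_t(z)>C_4$.

It remains to exclude that $Y_t(z)<3t^{1/5}$ for at least $\ell/2$ integers $t\in(\ell,2\ell]$. Suppose that this happens, and let $t$ be the last of them. Let $z'$ be the point closest to $z$ in a grid of mesh $e^{-t}/\ell$. By (a) and the bound $O_t(z)\le C\ell$, we have $|Y_i(z')|\le C\ell^{1/5}$ for at least $\ell/2$ integers $i\le t$, including $i=t$.

From any starting point, a standard Gaussian random walk makes on average at most $C\ell^{7/10}$ visits to this interval in $2\ell$ steps. By the Markov property, it makes $\ell/2$ visits with probability at most $Ce^{-c\ell^{3/10}}$. So the event at $z'$ has $\IP$-probability at most $\exp(-2t+C\ell^{1/5}-c\ell^{3/10})$. The sum over the $C\ell^2e^{2t}$ grid points, over $t$ and over $\ell$ is finite. The Borel--Cantelli lemma gives (b).

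\textbf{Part (c).} For a large constant $L$, let $A_w(z)$ be the event that $w-1<Y_t(z)\le w$, that $-1<Y_s(z)\le L(1+s)$ for all $s\le t$, and that $Y_i(z)\ge10\log i-L$ for $i=1,\dots,t$.

By \eqref{eq:killed}, the event $\{\min_{s\le t}Y_s>-1,\ w-1<Y_t\le w\}$ has probability $\asymp e^{-2t}\alpha_w$. Given this event, $1+Y$ is a mixture of three dimensional Bessel bridges. That is, it is the modulus of a Brownian bridge in $\R^3$ whose endpoints have norms $1$ and $1+Y_t$. Since $w\le t$, the upper constraint fails with small probability when $L$ is large. We bound the density of the bridge for $i\le t-t^{1/3}$, and its fluctuations for larger $i$. The logarithmic constraint then fails with probability at most
\[
\sum_{i\ge e^{(L-1)/10}}\frac{C(\log i)^3}{i^{3/2}}+\sum_{i\ge t^{1/3}}\frac{C(\log t)^3}{i^{3/2}}+Ct\,e^{-ct^{1/15}},
\]
which is small for $L$ and $t$ large. Hence $\IP(A_w(z))\asymp e^{-2t}\alpha_w$.

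Given $z,z'\in\mathcal S$, let $j$ be the least integer $j\ge1$ with $e^j|z-z'|\ge j$, replaced by $t$ if it exceeds $t$ or does not exist. We show that
\begin{equation}\label{eq:twopoint}
\IP(A_w(z)\cap A_{w'}(z'))\le Ce^{-4t}\alpha_w\alpha_{w'}\,j^{-5}e^{2j}.
\end{equation}
For each $D$, at most $Cj^2e^{2(t-j)}$ squares $D'$ can give the value $j$. So \eqref{eq:twopoint} proves (c).

If $j\ge t-1$, then \eqref{eq:twopoint} holds because $\alpha_w\ge t^5$. Let $j\le t-2$, and put
\[
k_u=\exp(-e^{2u}|z-z'|^2/2)\le\exp(-j^2e^{2(u-j)}/2).
\]
For $s\ge j$ we can write
\[
X_s(z)-X_j(z)=\int_j^sk_u\,dX_u(z')+\tilde B(\tau_s),\qquad\tau_s=\int_j^s(1-k_u^2)\,du,
\]
where the Brownian motion $\tilde B$ is independent of $\mathcal X_j$ and of $X_\cdot(z')$. We have $s-j-C\le\tau_s\le s-j$ and $\tau_t\ge c(t-j)$.

On $A_{w'}(z')$ we have $|X_u(z')|\le C(1+u)$. Integration by parts then bounds the stochastic integral by a constant. So, up to a bounded error, $Y(z)$ after time $j$ is a Brownian motion with drift $2$ run for time $\tau_t$. It starts from $v=Y_j(z)$, and $A_w(z)$ requires $\max(-1,10\log j-L)\le v\le L(1+j)$.

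We use \eqref{eq:killed} together with $(w-v)^2/(2\tau_t)\ge w^2/(2t)-v-C$ and $t/\tau_t\le Cj$. Given $\mathcal X_j$ and $X_\cdot(z')$, the probability of $A_w(z)$ is then, on $A_{w'}(z')$, at most
\[
C(v+2)\,w\,\tau_t^{-3/2}e^{-2(t-j)+2w-v-w^2/(2t)}\le Ce^{-2t}\alpha_w\,j^{3/2}e^{2j}(v+2)e^{-v}.
\]
Since $v\ge10\log j-L$, this gives \eqref{eq:twopoint}. \qed

\end{document}
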